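\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Complete rewriting systems and Bestvina--Brady groups]{Complete rewriting systems and tame combings for Bestvina--Brady groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a group which has a finite $2$-dimensional classifying space and a word problem soluble in linear time, but which has no finite complete rewriting system. No group quasi-isometric to it has one either. The group is not tame combable, which confirms a conjecture of Tschantz. It is a Bestvina--Brady group, and we determine exactly which finitely presented Bestvina--Brady groups are tame combable.
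\end{abstract}

\maketitle

\section{Introduction}
\label{sec_intro}

A finite complete rewriting system solves the word problem in a particularly simple way: one applies the rules, in any order, until none applies, and the result is a normal form \cite{BookOtto}. Many groups are known to have such a system, and the list continues to grow; see \cite{GrayLinton} for recent examples. It is much harder to prove that a group has none, since every finite generating set and every choice of normal forms has to be excluded.

The first general method is due to Squier. He proved that a monoid with a finite complete rewriting system is of type $\mathrm{FP}_3$ \cite{Squier87} and, with Otto and Kobayashi, that it has finite derivation type (FDT) \cite{SOK}. For finitely presented groups these two conditions coincide \cite{CremannsOtto}. More is true: a group with a finite complete rewriting system has a classifying space with finitely many cells in each dimension \cite{Anick,Brown}. Gray, Malheiro and Pride \cite{GMP} showed that, under suitable finiteness hypotheses, FDT passes from a monoid to a Sch\"utzenberger group. One of their aims was to rule out rewriting systems for monoids by means of the homology of these groups.

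This raises the question of whether, for groups, conditions of this kind are the only obstruction. The strongest of them is type $\mathrm{F}$, the existence of a finite classifying space. Must a group of type $\mathrm{F}$ with soluble word problem have a finite complete rewriting system? Squier's method cannot give a negative answer. A different obstruction, the absence of a regular language of normal forms, was established by Bodart \cite{Bodart} for a finitely presented group with soluble word problem, but that group has torsion and so is not of type $\mathrm{F}$.

There is one further necessary condition. Hermiller and Meier \cite{HM97} proved that groups with finite complete rewriting systems are \emph{tame combable} in the sense of Mihalik and Tschantz \cite{MT}. Tschantz conjectured that some finitely presented group is not tame combable (see \cite{BH}). As far as we know no such group has been found, and so this condition has never been used to exclude a rewriting system. Here we show that it fails for a group of type $\mathrm{F}$. This proves the conjecture and answers the question above in the negative.

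The results are stated in Section~\ref{sec_main}. Section~\ref{sec_prelims} contains background material. In Section~\ref{sec_wild} we establish the obstruction and construct the example, and in Section~\ref{sec_tame} we prove that our criterion is exact.

\section{Statement of main results}
\label{sec_main}

\begin{thm}
\label{thm_main}
There is a group $G$ with the following properties.
\begin{enumerate}[\normalfont (i)]
\item $G$ is the fundamental group of a finite aspherical $2$-complex.
\item $G$ is a subgroup of a right-angled Artin group, and its word problem is soluble in linear time.
\item Neither $G$ nor any group quasi-isometric to $G$ has a finite complete rewriting system.
\end{enumerate}
\end{thm}

The group comes from a well-known family. Let $L$ be a finite flag simplicial complex with vertex set $V$, where $|V|\geq 2$. Its right-angled Artin group is
\[
A_L=\lb\, V \mid st=ts \text{ whenever $s$ and $t$ are adjacent in $L$}\,\rb .
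\]
The \emph{Bestvina--Brady group} $H_L$ is the kernel of the homomorphism $h:A_L\to\ZZ$ sending every vertex to $1$. It is finitely presented if and only if $L$ is simply connected \cite{BB}.

For a vertex $z$ we write $\lk z$ for its link, $\st z$ for its closed star, and $L-z$ for the subcomplex of simplices not containing $z$. Suppose that $L$ is simply connected. By the Mayer--Vietoris sequence for $L=(L-z)\cup\st z$, each component of $L-z$ contains exactly one component of $\lk z$.

\begin{defn}
A vertex $z$ of a simply connected complex $L$ is \emph{knotted} if there is a component $K$ of $L-z$ for which $\pi_1(K\cap\lk z)\to\pi_1(K)$ is not surjective.
\end{defn}

The image of this map always generates $\pi_1(K)$ as a \emph{normal} subgroup, as a meridian does in a knot group. Theorem~\ref{thm_main} will be deduced from the following criterion.

\begin{thm}
\label{thm_criterion}
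Let $L$ be a finite simply connected flag complex with at least two vertices.
\begin{enumerate}[\normalfont (i)]
\item If $L$ has a knotted vertex, then no finitely presented group quasi-isometric to $H_L$ is tame combable, and no such group has a finite complete rewriting system.
\item If $L$ has no knotted vertex, then $H_L$ is tame combable.
\end{enumerate}
\end{thm}

Tame combability is known for asynchronously automatic groups and semihyperbolic groups \cite{MT}, for almost convex groups \cite{HM97}, and for stackable groups \cite{BH}. Hence the group constructed for Theorem~\ref{thm_main} also gives the following.

\begin{cor}
There is a group of type $\mathrm{F}$ with soluble word problem which is not tame combable. It is not stackable, asynchronously automatic or semihyperbolic, and it is not almost convex with respect to any finite generating set.
\end{cor}

We add some comments on these results.

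\smallskip

\noindent $\bullet$ The group $G$ has FDT and is of type $\mathrm{FP}_\infty$. Like every finitely presented Bestvina--Brady group, it satisfies a quartic isoperimetric inequality \cite{Dison}. So even a finite classifying space together with a polynomial Dehn function does not guarantee a finite complete rewriting system.

\smallskip

\noindent $\bullet$ Right-angled Artin groups have finite complete rewriting systems \cite{HM95}. Thus the property is not inherited by normal subgroups of type $\mathrm{F}$ with infinite cyclic quotient. Our obstruction is invariant under quasi-isometry, so it says nothing about the corresponding problem for subgroups of finite index \cite{PrideWang}.

\smallskip

\noindent $\bullet$ Two ingredients of the proofs are due to Bestvina and Brady \cite{BB}: the rescaled copies of $L$ inside a level set of $h$, and the filtration of that level set used in Section~\ref{sec_tame}. They detect such copies by projecting onto the link of a vertex; see also \cite{Leary}. We project away from a whole line instead. The line meets the level set in a single point, but it detects infinitely many of the copies at once.

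\section{Preliminaries}
\label{sec_prelims}

\subsection*{Tame complexes}

A subcomplex is \emph{cofinite} if it contains all but finitely many cells. A cofinite subcomplex of a connected locally finite complex has finitely many components.

\begin{defn}
A connected locally finite complex is \emph{tame} if every component of every cofinite subcomplex has finitely generated fundamental group.
\end{defn}

This depends only on the $2$-skeleton. Let $Z$ be the universal cover of a finite $2$-complex with fundamental group $G$. Mihalik and Tschantz \cite{MT} proved that $G$ is tame combable if and only if, for every finite subcomplex $C$, each component of $Z\setminus C$ has finitely generated fundamental group. This is equivalent to tameness of $Z$. Indeed, after subdivision $Z\setminus C$ deformation retracts onto a cofinite subcomplex, and adding finitely many cells preserves finite generation. We shall work only with tame complexes, and combings will play no further part.

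\subsection*{Rewriting systems}

A rewriting system over an alphabet $B$ is a set $\mathfrak{R}$ of rules $l\to r$ with $l,r\in B^*$. A rule is applied to a word by replacing a factor $l$ by $r$. The system is \emph{complete} if there is no infinite sequence of applications of rules, and each element of the monoid $\lb B\mid\mathfrak{R}\rb$ is represented by exactly one irreducible word. It is \emph{finite} if $B$ and $\mathfrak{R}$ are finite.

Suppose that this monoid is a group $G$. The \emph{Cayley complex} has vertex set $G$ and an edge $(g,b)$ from $g$ to $gb$ for each $g\in G$ and $b\in B$. For each $g\in G$ and each rule $l\to r$ it has a $2$-cell bounded by the two paths from $g$ labelled $l$ and $r$. It is the universal cover of the presentation complex.

In view of \cite{MT}, the next result is the theorem of Hermiller and Meier \cite{HM97} quoted in the introduction. We include a direct proof.

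\begin{prop}
\label{prop_rewriting}
The Cayley complex $Z$ of a finite complete rewriting system for a group is tame.
\end{prop}

\begin{proof}
Let $\hat g$ be the irreducible word representing $g$. Prefixes of irreducible words are irreducible, so the edges $(g,b)$ with $\hat g b$ irreducible form a spanning tree of $Z$.

Let $e=(g,b)$ be an edge outside the tree. Then $\hat g b$ has the form $ul$ for some rule $l\to r$. Choose one such rule, and let $c(e)$ be the corresponding $2$-cell based at the vertex $u$. The side of $c(e)$ labelled $l$ consists of tree edges followed by $e$. In particular the map $e\mapsto c(e)$ is injective.

Write $w\succ w'$ if $w'$ is obtained from $w$ by a non-empty sequence of steps, each of which applies a rule or deletes the last letter. This relation is well founded. Indeed, an infinite sequence of steps contains infinitely many applications of rules, and by retaining the deleted letters we would obtain an infinite rewriting sequence. If $(g',b')$ is an edge on the side of $c(e)$ labelled $r$, then $ur$ has a prefix $w'b'$ in which $w'$ represents $g'$. Hence $\hat g b\succ \hat{g}'b'$.

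Now let $Z'$ be a cofinite subcomplex. The group $\pi_1(Z'\cup Z^{(1)})$ is generated by the edges outside the tree. If $c(e)$ lies in $Z'$, then it expresses the generator $e$ in terms of generators that are smaller with respect to $\succ$. By well-founded induction, the group is generated by the finitely many edges $e$ for which $c(e)$ is not in $Z'$. Finally, $Z'\cup Z^{(1)}$ is obtained from $Z'$ by adding vertices and edges. So the fundamental group of each component of $Z'$ is a free factor of $\pi_1(Z'\cup Z^{(1)})$, and is therefore finitely generated.
\end{proof}

\subsection*{Right-angled Artin groups}

From now on $L$ is as in Theorem~\ref{thm_criterion}, and we write $A=A_L$ and $H=H_L$. Let $|g|$ denote the length of $g\in A$ with respect to $V$. A \emph{swap} interchanges two consecutive letters $s^{\pm1}$ and $t^{\pm1}$ of a word, where $s$ and $t$ are adjacent in $L$. A word of minimal length among those representing the same element is called \emph{reduced}. We use the standard facts that every word can be brought to a reduced word by swaps and free cancellations, and that two reduced words for the same element differ by swaps; see for example \cite{HM95}. Multiplication by a generator changes length by exactly one.

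Let $X$ be the standard contractible cube complex on which $A$ acts freely \cite{BB}. Its $1$-skeleton is the Cayley graph of $A$. For each $g\in A$ and each simplex $\sigma$ of $L$ there is a cube spanned by the edges from $g$ to $gs$, where $s\in\sigma$. The map $h$ extends to a map $X\to\RR$ which is affine on cubes. The level set
\[
Y=h^{-1}(0)
\]
is a complex whose cells are its non-empty intersections with cubes. It has the same dimension as $L$, and $H$ acts on it freely and cocompactly. By \cite{BB}, $Y$ is simply connected, and it is contractible if $L$ is contractible.

\section{The obstruction given by a knotted vertex}
\label{sec_wild}

In this section we prove Theorem~\ref{thm_criterion}(i) and Theorem~\ref{thm_main}. Fix a knotted vertex $z$ and a component $K$ of $L-z$ such that, with $N=K\cap\lk z$, the map $\pi_1(N)\to\pi_1(K)$ is not surjective. The steps are as follows.

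\begin{enumerate}[(I)]
\item We map the part of $X^{(2)}$ away from the line $\lb z\rb$ to a complex $T$ made of infinitely many copies of $L-z$.
\item We show that the loops in the $k$-th copy of $K$ are images of loops which stay close to $H$ and, for large $k$, far from the identity.
\item We transfer these loops to an arbitrary Cayley complex and deduce that it is not tame.
\item We construct a contractible $2$-complex with a knotted vertex.
\end{enumerate}

\subsection*{(I) Projecting away from a line}

Let $X^z$ be the subcomplex of $X^{(2)}$ consisting of the cells with no vertex in the subgroup $\lb z\rb$. Take a copy of $L-z$ for each $k\in\ZZ$, and let $T$ be obtained by identifying all these copies along $\lk z$. Since $L$ is flag, $\lk z$ is a full subcomplex, and so $T$ is a simplicial complex.

Let $g\in A\setminus\lb z\rb$ and let $w$ be a reduced word for $g$. Call an occurrence of $z^{\pm1}$ in $w$ \emph{leading} if every earlier letter is of the form $s^{\pm1}$ with $s\in\st z$. Let $k(g)$ be the sum of the exponents of the leading occurrences, and let $w'$ be the word obtained by deleting them. Let $I(g)$ be the set of vertices $s$ such that some occurrence of $s^{\pm1}$ in $w'$ is preceded only by letters adjacent to $s$.

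A swap in $w$ does not affect which occurrences are leading, and it changes $w'$ by at most a swap. So $k(g)$ and $I(g)$ depend only on $g$. The word $w'$ is non-empty because $g\notin\lb z\rb$, and hence $I(g)\neq\varnothing$. The vertices in $I(g)$ are pairwise adjacent. Also $z\notin I(g)$, since an occurrence of $z^{\pm1}$ preceded in $w'$ only by neighbours of $z$ would have been leading. Thus $I(g)$ is a simplex of $L-z$. We define $\tau(g)$ to be this simplex in the copy numbered $k(g)$, regarded as a simplex of $T$.

\begin{lem}
\label{lem_face}
If $g$ and $g'$ are adjacent vertices of $X^z$ and $|g'|=|g|+1$, then $\tau(g)$ is a face of $\tau(g')$.
\end{lem}

\begin{proof}
If $w$ is a reduced word for $g$, then $g'$ has a reduced word $wx$ with $x$ a letter. Suppose that $x$ is a leading occurrence of $z^{\pm1}$. Then $(wx)'=w'$, and all the letters of $w'$ come from $\lk z$. So $I(g')=I(g)$ is a simplex of $\lk z$, along which the copies have been identified, and $\tau(g')=\tau(g)$. Otherwise $k(g')=k(g)$ and $(wx)'=w'x$, which gives $I(g)\subseteq I(g')$.
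\end{proof}

\begin{lem}
\label{lem_rho}
There is a continuous map $\rho:X^z\to T$ which sends each vertex $g$ to the barycentre of $\tau(g)$ and is linear on edges.
\end{lem}

\begin{proof}
Lemma~\ref{lem_face} defines $\rho$ on the $1$-skeleton. Around a square of $X^z$, consecutive vertices have lengths differing by one. So, starting at a shortest vertex, the lengths are $n,n+1,n+2,n+1$ or $n,n+1,n,n+1$. In the first case the boundary of the square is mapped into a single simplex. In the second it is mapped into the union of two simplices with a non-empty common face. Both sets are contractible, so $\rho$ extends over the square.
\end{proof}

\subsection*{(II) Rescaled copies of $K$}

Let $\Gamma$ be the $1$-skeleton of $K$, with its edges oriented arbitrarily, and let $K_k\subseteq T$ be the copy of $K$ numbered $k$. For $k\geq1$ define $\gamma_k:\Gamma\to X^{(1)}$ as follows. A vertex $s$ is sent to $z^ks^{-k}$. An edge from $s$ to $t$ is sent to the path from $z^ks^{-k}$ labelled $(t^{-1}s)^k$. This path ends at $z^kt^{-k}$ because $s$ and $t$ commute.

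\begin{lem}
\label{lem_copies}
The image of $\gamma_k$ lies in $X^z$, and $\rho\gamma_k$ is homotopic to the inclusion of $\Gamma$ as the $1$-skeleton of $K_k$. On the image of each edge, every second vertex, including the two ends, belongs to $H$ and has length $2k$.
\end{lem}

\begin{proof}
The vertices on the image of the edge from $s$ to $t$ have the form
\[
g=z^ks^{-i}t^{-j},\qquad i,j\geq0,\quad i+j\in\{k,k+1\},
\]
and the two values of $i+j$ alternate. Passing to the abelianisation shows that these words are reduced and that $g\notin\lb z\rb$. When $i+j=k$ we have $h(g)=0$ and $|g|=2k$. In all cases $k(g)=k$ and $I(g)\subseteq\{s,t\}$. At the two ends $I(g)$ is $\{s\}$ and $\{t\}$ respectively. So $\rho\gamma_k$ sends each vertex of $\Gamma$ to the corresponding vertex of $K_k$, and each edge into the corresponding edge.
\end{proof}

\subsection*{(III) Passing to a Cayley complex}

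The next lemma is where we use the fact that $H$ meets $\lb z\rb$ only in the identity.

\begin{lem}
\label{lem_fill}
For each $m$ there is $n$ such that every closed edge path in $X$ of length at most $m$, passing through an element $g\in H$ with $|g|>n$, lies in $X^z$ and is null-homotopic there.
\end{lem}

\begin{proof}
Up to translation there are finitely many closed paths of length at most $m$, and $X^{(2)}$ is simply connected. So there is $r$ such that each such path through $g$ is null-homotopic in a subcomplex of $X^{(2)}$ whose vertices are within distance $r$ of $g$. Suppose that $z^i$ is one of these vertices and that $g\in H$. Then $|i|=|h(z^i)-h(g)|\leq r$, and so $|g|\leq2r$. We may therefore take $n=2r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_criterion}(i)]
Let $G$ be quasi-isometric to $H$, and let $Z$ be the Cayley complex of any finite presentation of $G$. By Proposition~\ref{prop_rewriting} it is enough to prove that $Z$ is not tame.

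Let $f:G\to H$ and $\bar f:H\to G$ be quasi-inverse quasi-isometries. Both are finite-to-one. Extend $f$ over the edges of $Z$ by shortest edge paths in $X$. These paths have bounded length, and so do the images of the boundaries of the $2$-cells. For any $n$, only finitely many cells of $Z$ have a vertex $g$ with $|f(g)|\leq n$. Lemma~\ref{lem_fill}, applied to boundaries of $2$-cells and to edges traversed in both directions, therefore gives a cofinite subcomplex $Z'$ of $Z$ over which $f$ extends to a continuous map
\[
F:Z'\to X^z .
\]

Next define $\delta_k:\Gamma\to Z$. Take the vertices of $H$ on $\gamma_k$ described in Lemma~\ref{lem_copies}, apply $\bar f$ to them, and join the images of consecutive ones by shortest paths in $Z$. Consecutive vertices differ by one of the finitely many elements $t^{-1}s$, so the lengths of these paths are bounded independently of $k$. The vertices in question have length $2k$, and $\bar f$ is finite-to-one. Hence $\delta_k(\Gamma)\subseteq Z'$ for all large $k$.

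Join each of these vertices $g$ to $f\bar f(g)$ by a shortest path in $X$. These paths also have bounded length. Together with the pieces of $\gamma_k$ and $F\delta_k$ between consecutive vertices, they form closed paths of bounded length, each passing through an element of $H$ of length $2k$. By Lemma~\ref{lem_fill}, the maps $F\delta_k$ and $\gamma_k$ are homotopic in $X^z$ for all large $k$. By Lemma~\ref{lem_copies},
\begin{equation}
\label{eqn_copy}
\text{$\rho F\delta_k$ is homotopic to the inclusion $\Gamma\to K_k$ for all large $k$.}
\end{equation}

The graph $\Gamma$ is connected and $Z'$ has finitely many components. So one component $Z''$ contains $\delta_k(\Gamma)$ for infinitely many $k$. The map $\rho F$ sends $Z''$ into the component $T_0=\bigcup_{j\in\ZZ}K_j$ of $T$.

Suppose that $\pi_1(Z'')$ is finitely generated. Then it is generated by based loops in a finite connected subcomplex of $Z''$, and the image of this subcomplex under $\rho F$ lies in a finite union $\bigcup_{j\in J}K_j$. Choose $k\notin J$ such that $\delta_k(\Gamma)\subseteq Z''$ and \eqref{eqn_copy} holds. Put
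\[
P=\pi_1\Bigl(\bigcup_{j\neq k}K_j\Bigr),\qquad Q=\pi_1(K_k).
\]
The union defining $P$ retracts onto any one of its copies of $K$, by a map fixing $N$. So the maps from $\pi_1(N)$ to $P$ and to $Q$ have the same kernel. Writing $M$ for their common image, van Kampen's theorem gives an amalgamated product
\[
\pi_1(T_0)=P*_MQ .
\]

The image of $\pi_1(Z'')$ in this group is conjugate into $P$, since $k\notin J$. By \eqref{eqn_copy} it contains a conjugate of $Q$. Thus $Q$ is conjugate into $P$. In the Bass--Serre tree, $Q$ therefore fixes a vertex other than its own, and so it fixes an edge at its own vertex. But $Q$ permutes the edges at that vertex as it permutes the cosets $Q/M$. Hence $M=Q$, contradicting the choice of $z$ and $K$. So $\pi_1(Z'')$ is not finitely generated, and $Z$ is not tame.
\end{proof}

\subsection*{(IV) The example}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
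Triangulate the presentation complex of the trefoil group
\[
\lb\, x,y \mid xyx=yxy \,\rb
\]
so that the loop $x$ is a subcomplex. Let $K$ be the barycentric subdivision, and let $N\subseteq K$ be the subdivided loop $x$. Then $K$ is flag and $N$ is a full subcomplex. Let $L$ be obtained from $K$ by attaching a cone on $N$ with apex $z$. Then $L$ is a finite flag complex of dimension $2$. Its fundamental group is $\lb x,y\mid xyx=yxy,\ x=1\rb$, which is trivial, and its Euler characteristic is $1$. So $L$ is contractible.

We have $L-z=K$ and $\lk z=N$. The group $\pi_1(N)$ is cyclic, whereas $\pi_1(K)$ maps onto the symmetric group of degree three by $x\mapsto(1\,2)$, $y\mapsto(2\,3)$. Hence $z$ is knotted.

Let $G=H_L$. It acts freely and cocompactly on the contractible $2$-complex $Y$, which proves (i). It is a finitely generated subgroup of $A_L$, whose word problem is soluble in linear time \cite{Wrathall}, and this proves (ii). A group with a finite complete rewriting system is finitely presented, so (iii) follows from Theorem~\ref{thm_criterion}(i).
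\end{proof}

\section{Complexes with no knotted vertex}
\label{sec_tame}

We now prove Theorem~\ref{thm_criterion}(ii) by showing that $Y$ is tame when $L$ has no knotted vertex. We build $Y$ from pieces indexed by the elements of $A$, and show that in any cofinite subcomplex only finitely many pieces contribute new loops.

A pair of complexes $(W,W_0)$ is \emph{$0$-connected} if every component of $W$ meets $W_0$. It is \emph{$1$-connected} if, in addition, every path in $W$ with ends in $W_0$ is homotopic relative to its ends to a path in $W_0$. Both properties are transitive and pass to increasing unions. If $(W_1,W_1\cap W_2)$ has either property, then so does $(W_1\cup W_2,W_2)$, as one sees by cutting an edge path into subpaths lying in $W_1$ or in $W_2$. A vertex $s$ of $L$ is not knotted precisely when $(L-s,\lk s)$ is $1$-connected.

\subsection*{A filtration of the level set}

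Let $v\in A$ and let $\sigma$ be a simplex of $L$. Here we allow $\sigma$ to be empty, and regard the empty simplex as belonging to every subcomplex. The coset $v\lb\sigma\rb$ spans a subcomplex of $X$ isomorphic to $\RR^\sigma$, which we call a \emph{flat}. A non-empty intersection of flats is a flat. Taking $v$ as origin, we identify the union of the flats through $v$ with the set of $x\in\RR^V$ whose support is a simplex. For a subcomplex $S$ of $L$ put
\[
Y(v,S)=\Bigl\{\,x\in\RR^V : \supp x\in S,\ \sum_{s\in V}x_s=-h(v)\Bigr\}.
\]
This is a subcomplex of $Y$.

\begin{lem}
\label{lem_slice}
If $h(v)=0$ then $Y(v,S)$ is contractible. If $h(v)\neq0$ then $Y(v,S)$ deformation retracts onto a copy of $S$, compatibly with inclusions of subcomplexes.
\end{lem}

\begin{proof}
In the first case $Y(v,S)$ is a cone. In the second, we may assume by symmetry that $c=-h(v)$ is positive. The points with non-negative coordinates form a copy of $S$. Given $x$, replace its negative coordinates by zero and rescale so that the sum is $c$. The straight line from $x$ to the resulting point gives the required deformation.
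\end{proof}

Let $D(v)$ be the set of vertices $s$ such that some reduced word for $v$ ends in $s^{\pm1}$. It is a simplex, and it is non-empty when $v\neq1$. In that case
\[
L_v=\bigcup_{s\in D(v)}\st s
\]
is a non-empty connected subcomplex of $L$. If $\sigma$ is a simplex disjoint from $D(v)$, then $|va|=|v|+|a|$ for all $a\in\lb\sigma\rb$. We write $a_s$ for the exponent of $s$ in such an element $a$.

List the elements of $A$ as $v_0=1,v_1,v_2,\ldots$ in order of non-decreasing length, and put $Y_n=\bigcup_{i\leq n}Y(v_i,L)$. Then $Y=\bigcup_nY_n$.

\begin{lem}
\label{lem_meet}
For $n\geq1$ and $v=v_n$ we have $Y(v,L)\cap Y_{n-1}=Y(v,L_v)$.
\end{lem}

\begin{proof}
If $x\in Y(v,L_v)$, then $\supp x\cup\{s\}$ is a simplex for some $s\in D(v)$. The corresponding flat through $v$ contains both $x$ and a vertex shorter than $v$. So $x\in Y_{n-1}$.

Conversely, let $x\in Y(v,L)\cap Y_{n-1}$ and put $\sigma=\supp x$. We must show that $\sigma\in L_v$, and we may assume that $\sigma$ is disjoint from $D(v)$. Rounding the coordinates of $x$ away from zero gives a vertex $g=va$ of the smallest cube containing $x$, with $\supp a=\sigma$ and $|g|=|v|+|a|$.

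This cube also lies in the flat spanned by some coset $v'\lb\sigma'\rb$ with $v'\neq v$ and $|v'|\leq|v|$. Let $u$ be a shortest element of that coset. Then $\sigma'$ is disjoint from $D(u)$, so $u$ is the only shortest element. It follows that $u\neq v$ and $|u|\leq|v|$. Write $g=ub$ with $b\in\lb\sigma'\rb$, so that $|g|=|u|+|b|$. Then $b\neq a$ and $|b|\geq|a|$.

Both $a$ and $b$ are represented by suffixes of reduced words for $g$. Hence their supports lie in the simplex $D(g)$, and a vertex occurring in both has the same sign in both. So $|b_s|>|a_s|$ for some $s$. In a reduced word for $g$, the last $|b_s|$ occurrences of $s^{\pm1}$ can be moved to the end by swaps. At least one of them remains after the suffix $a$ is deleted, and therefore $s\in D(v)$. Since $\sigma\cup\{s\}\subseteq D(g)$, we have $\sigma\in\st s\subseteq L_v$.
\end{proof}

\subsection*{Removing finitely many cells}

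Fix a cofinite subcomplex $Y\setminus C$ of $Y$, where $C$ is a finite union of open cells. For a subcomplex $W$ of $Y$ write $W^\circ=W\setminus C$.

\begin{lem}
\label{lem_far}
For all but finitely many $v\in A$ the following holds. If $C$ meets $Y(v,L)$, then there is $s\in D(v)$ such that $C$ is disjoint from $Y(v,L-s)$.
\end{lem}

\begin{proof}
Choose $R$ such that, for each point of $C$, the vertices of the smallest cube containing it have length at most $R$. Let $|v|>R+2R|V|$ and let $x\in C\cap Y(v,L)$. Let $g=va$ be a vertex of the smallest cube containing $x$. Then $|a|>2R|V|$, so $|a_s|>2R$ for some $s$. When the product $ga^{-1}=v$ is reduced, at most $R$ letters of $a^{-1}$ cancel. The letters of $a^{-1}$ commute with each other, and so $s\in D(v)$.

Let $y$ be any point of $C\cap Y(v,L)$, and let $g'=va'$ be any vertex of the smallest cube containing $y$. Then $|a'_s-a_s|\leq|g^{-1}g'|\leq2R$, so $a'_s$ is non-zero and has the sign of $a_s$. Hence $y_s\neq0$.
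\end{proof}

\begin{lem}
\label{lem_nonew}
Suppose that $L$ has no knotted vertex. Then for all but finitely many $v\in A$ the pair $(Y(v,L)^\circ,Y(v,L_v)^\circ)$ is $1$-connected.
\end{lem}

\begin{proof}
Let $v\neq1$ satisfy the conclusion of Lemma~\ref{lem_far}. By Lemma~\ref{lem_slice}, $Y(v,L)$ is simply connected and $Y(v,L_v)$ is non-empty and connected. This settles the case in which $C$ misses $Y(v,L)$.

Otherwise take $s$ as in Lemma~\ref{lem_far} and put $W=Y(v,\st s)^\circ$. Then
\[
Y(v,L)^\circ=Y(v,L-s)\cup W,\qquad Y(v,L-s)\cap W=Y(v,\lk s).
\]
Since $s$ is not knotted, Lemma~\ref{lem_slice} shows that $(Y(v,L-s),Y(v,\lk s))$ is $1$-connected. Hence so is $(Y(v,L)^\circ,W)$. The complex $L_v$ is connected and contains $\st s$, so $(L_v-s,\lk s)$ is $0$-connected. The same argument then shows that $(Y(v,L_v)^\circ,W)$ is $0$-connected.

Now take a path in $Y(v,L)^\circ$ with ends in $Y(v,L_v)^\circ$. Extend it at both ends, inside $Y(v,L_v)^\circ$, to a path with ends in $W$. The extended path can be homotoped into $W$, and so the original path can be homotoped into $Y(v,L_v)^\circ$.
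\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_criterion}(ii)]
By Lemmas~\ref{lem_meet} and \ref{lem_nonew}, there is $m$ such that $(Y_n^\circ,Y_{n-1}^\circ)$ is $1$-connected for all $n>m$. So $(Y^\circ,Y_m^\circ)$ is $1$-connected.

The complex $Y_m^\circ$ is a finite union of subcomplexes $E^\circ$, where $E$ is the intersection of $Y$ with a flat. Every non-empty intersection of these subcomplexes has the same form. Each $E^\circ$ is a Euclidean space with finitely many open cells removed, and so has the homotopy type of a finite complex. By induction on the number of subcomplexes, $Y_m^\circ$ has the homotopy type of a finite complex as well. Thus each component of $Y^\circ$ has finitely generated fundamental group. Since $C$ was arbitrary, $Y$ is tame, and $H$ is tame combable.
\end{proof}

\begin{remark}
Tame combability implies the property QSF of Brick and Mihalik \cite{BM,MT}. The filtration above shows that $H_L$ is QSF whether or not $L$ has a knotted vertex. Indeed, each $Y_n$ is simply connected, by Lemmas~\ref{lem_slice} and \ref{lem_meet} and van Kampen's theorem. Intersect $Y_n$ with a large closed ball about the identity in the $\ell^1$-metric of $X$. This replaces each of the finitely many Euclidean spaces $E$ covering $Y_n$, and each of their non-empty intersections, by a non-empty convex polytope. So it does not change the homotopy type. Hence $Y$ is exhausted by compact simply connected polyhedra, which implies QSF.

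The group of Theorem~\ref{thm_main} is therefore QSF but not tame combable. This conflicts with the equivalence of the two conditions stated in \cite{FunarOtera}, on which nothing above depends.
\end{remark}

\end{document}
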